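\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bY}{\mathbf Y}
\newcommand{\sS}{\mathsf S}
\newcommand{\sw}{\mathsf w}
\newcommand{\hx}{\widehat\xi}
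\newcommand{\hF}{\widehat F}

\title{\bf Long-distance asymptotics and edge singularities\\ of the massless XXZ Heisenberg chain in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Luttinger liquid asymptotics of the transverse and longitudinal two-point functions of the infinite XXZ chain, for every anisotropy $-1<\Delta<1$ and every field strictly between zero and saturation. The exponents are given by the dressed charge and the amplitudes by rescaled form factors of the finite chain. The leading amplitudes are shown to be non-zero. At rational magnetization and small momentum we also prove the power law, with a momentum-dependent exponent, at the lower edge of both dynamical structure factors, provided the dispersion has non-zero curvature at the Fermi point. The proofs control the whole form factor expansion and use no string hypothesis. They rest on an exact energy identity that excludes complex Bethe roots at low energy, on form factor estimates that are uniform in the number of particles and holes, and on a polynomial bound for finite-size corrections.
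\end{abstract}

\section{Introduction}

This article pursues the form factor approach to the correlation functions of massless integrable models. Kitanine, Kozlowski, Maillet, Slavnov and Terras \cite{FF} determined the large-size behavior of the particle-hole form factors of the XXZ chain, as a first step towards the asymptotics of its correlation functions. Our goal is to derive these asymptotics rigorously, in the infinite chain and in the whole regime considered there.

We work with the periodic chain of even length $M$,
\begin{equation}\label{H}
H=\sum_{k=1}^M\bigl(\sigma^x_k\sigma^x_{k+1}+\sigma^y_k\sigma^y_{k+1}+\Delta(\sigma^z_k\sigma^z_{k+1}-1)\bigr)-\frac h2\sum_{k=1}^M\sigma^z_k ,
\end{equation}
where $\Delta=\cos\zeta$, $0<\zeta<\pi$, and $h$ lies between $0$ and the saturation field $4(1+\Delta)$. A ground state two-point function is a sum over all eigenstates of \eqref{H}, each weighted by the squared modulus of its form factor.

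Luttinger liquid theory \cite{LP,Hal} predicts that these functions decay as powers of the distance, with exponents given by the dressed charge \cite{BIK}. Its nonlinear extension \cite{PKKG,PWA,IG} predicts that their Fourier transforms behave as powers of the distance to the edge of the spectrum, with exponents that vary with the momentum. Both predictions were recovered by summing form factors in \cite{Sum,Dyn}; see also \cite{SGCI} for the link between amplitudes and form factors. Kozlowski \cite{Koz2} extended this analysis to a series that includes bound states. These derivations assume that one knows which eigenstates contribute, and either that the sum may be exchanged with the large-size asymptotics of its terms or that the resulting series converges.

Rigorous results are more limited. The case $\Delta=0$ is that of free fermions, and longitudinal correlations at small $|\Delta|$ were obtained by renormalization \cite{BM}. The condensation of real Bethe roots was proved in \cite{Koz1}. At zero field, the six-vertex height function is now known to converge to the Gaussian free field \cite{DKLM,OAI}, and Ryan \cite{Ryan} proved polynomial bounds on the transverse correlations for $-1/2\le\Delta\le1$. We know of no published proof of either prediction in non-zero field outside the perturbative regime.

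Three difficulties have to be overcome. First, the sum contains states with complex roots, whose structure is not known. We prove an exact identity for the energy of an arbitrary eigenstate, and deduce that all roots are real below the excitation energy $h/2$. Second, the asymptotics of \cite{FF} concern a fixed number of particles and holes, and the determinant formulas behind them degenerate when the shift function takes integer values. We obtain uniform estimates at complex twist and return to the real axis by subharmonicity. Third, these estimates lose factors $M^{o(1)}$, so they can only be used when $M$ is at most a power of the distance. We show that such a chain already approximates the infinite one. For this we adapt the polynomial method that Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} introduced for random matrices. The final summation then follows the scheme of \cite{Sum,Dyn}.

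Section~\ref{S2} describes the Bethe states with real roots, and section~\ref{S3} states the results. The three difficulties are treated in sections \ref{S4}, \ref{S5} and \ref{S6}. The form factors are summed in section~\ref{S7}. The appendix shows that the amplitudes do not vanish.

\section{Bethe states of the model\label{S2}}

Energies are counted from the fully polarized state. The constants $c,C>0$ may change from line to line. They do not depend on $M$ or on the state.

\subsection{Thermodynamic limit of the ground state}

The bare momentum, phase and energy are
\[
p_0(\la)=i\log\frac{\sinh(i\zeta/2+\la)}{\sinh(i\zeta/2-\la)},\qquad
\vartheta(\la)=i\log\frac{\sinh(i\zeta+\la)}{\sinh(i\zeta-\la)},\qquad
\ve_0=h-2p_0'\sin\zeta ,
\]
and $K=\vartheta'$. The dressed quantities $p'$, $\ve$, $Z$ and $\phi(\cdot,\nu)$ solve
\begin{equation}\label{int}
f(\la)+\frac1{2\pi}\int_{-q}^qK(\la-\mu)f(\mu)\,d\mu=f_0(\la)
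\end{equation}
with $f_0=p_0'$, $\ve_0$, $1$ and $\vartheta(\cdot-\nu)/2\pi$ respectively. Here $p(0)=0$, and $q$ is fixed by $\ve(q)=0$. We put
\[
k_F=p(q)=\pi D,\qquad \cZ=Z(q),\qquad e(k)=\ve\bigl(p^{-1}(k_F+k)\bigr),\qquad v=e'(0).
\]
The following facts are proved in \cite{DGK}. The operator in \eqref{int} is invertible, and $q$ exists and is unique. One has $p'>0$, $0<D<1/2$ and $v>0$. The even function $\ve$ increases to $h$ on $\R^+$. Finally $1/2<Z<1$ if $\Delta>0$, and $Z\ge1$ if $\Delta\le0$. We also use the relations \cite[\S3]{FF}
\begin{equation}\label{phi}
1+\phi(q,q)=\tfrac12(\cZ+\cZ^{-1}),\qquad \phi(-q,q)=\tfrac12(\cZ-\cZ^{-1}),
\end{equation}
and the inequality
\begin{equation}\label{Z}
\cZ^2>1/2 .
\end{equation}
To see \eqref{Z} for $\Delta>0$, write $Z=Z_\infty+R*(Z\mathbf 1_{|\la|>q})$. Here $Z_\infty=\pi/2(\pi-\zeta)$, and the resolvent $R$ on the whole line is positive and even, with mass $1-Z_\infty$ \cite{DGK}. In the Neumann series for $Z(q)$, keep only the paths that stay to the right of $q$. Sparre Andersen's theorem on symmetric random walks gives
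\[
\cZ\ge Z_\infty\sum_{n\ge0}\binom{2n}{n}4^{-n}(1-Z_\infty)^n=Z_\infty^{1/2}.
\]

\subsection{Excited states with real roots}

Let $N=DM+O(1)$, $s\in\{0,1\}$ and $N'=N+s$. In terms of the counting function
\[
\hx(\la)=\frac{p_0(\la)}{2\pi}-\frac1{2\pi M}\sum_{k=1}^{N'}\vartheta(\la-\mu_k),
\]
the Bethe equations with twist $\kappa=e^{2\pi i\alpha}$ read
\begin{equation}\label{BE}
M\hx(\mu_k)=x_k-\frac{N'+1}2+\beta,\qquad \beta=\ell+\alpha,\qquad x_k=k+Y^+_{N'+1-k}-Y^-_k .
\end{equation}
Here $\ell\in\mathbb Z$ is the Umklapp number, and we put $L=2+|\ell|$. The pair of Young diagrams $\bY=(Y^+,Y^-)$ has $|\bY|$ boxes in all. Let $c_\square$ be the content of a box (column index minus row index). A box of $Y^+$ moves an integer from $N'+c_\square$ to $N'+c_\square+1$, and $Y^-$ acts in the same way at the other end.

The state $\psi_g$ has $s=\beta=0$ and $\bY=\emptyset$. Its roots are $\la_j$, its counting function is $\hx_g$ and its energy is $E_g$. The ground states of \eqref{H} are of this form, with $N/M\to D$ \cite{YY,Koz1}.

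For the edge singularities we need two more reference states, labeled by $\iota=\pm1$. For $\iota=1$ take for $Y^+$ a column of $n_*$ boxes. The integers then fill the block $\{1,\dots,N'+1\}$ except for a hole at $x_*=N'+1-n_*$. For $\iota=-1$ take a row, which gives the block $\{1,\dots,N'-1\}$ and a particle at $x_*=N'+n_*$. Put $k_*=2\pi n_*/M$ and define $\la_*$ by $p(\la_*)=k_F-\iota k_*$. The label $\iota=0$ refers to the plain block $\{1,\dots,N'\}$. To \emph{dress} a reference state by $\bY$ means to let the diagrams act on the two ends of its block.

\begin{lemma}\label{roots}
Let $L/M$, $|\bY|/M$ and $k_*$ be small, and $|\alpha|\le1$. The Bethe equations of the dressed state have a unique solution with $\hx$ close to $\xi=p/2\pi$, and it is holomorphic in $\alpha$. Put
\[
\hF=M(\hx_g-\hx)+\beta-\frac s2,\qquad \fn=\sum_k\delta_{\mu_k}-\sum_j\delta_{\la_j}.
\]
For $f$ holomorphic near $[-q,q]$, and up to errors $O((L^2+|\bY|)/M)$,
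\begin{align}
\hF&\simeq F=\bigl(\beta-\tfrac s2\bigr)Z+(s+\iota)\phi(\cdot,q)-\iota\phi(\cdot,\la_*),\label{F}\\
\fn[f]&\simeq\int_{-q}^qFf'\,d\la+(s+\iota)f(q)-\iota f(\la_*).\label{n}
\end{align}
The dressing changes $\hF$ and $\fn$ by $O(|\bY|/M)$, and $\partial_\alpha\hF=Z+O(L/M)$.
\end{lemma}

\begin{proof}
Let $\fm$ be a linear functional on the bounded holomorphic functions on a narrow fixed neighborhood of $[-D/2,D/2]$. Consider the equation
\begin{equation}\label{fix}
\hx(\la)=\frac{p_0(\la)}{2\pi}-\frac1{2\pi}\fm\bigl[\vartheta(\la-\hx^{-1}(\cdot))\bigr]
\end{equation}
for a bounded holomorphic function $\hx$ near $[-q,q]$. For $\fm_0=\int_{-D/2}^{D/2}$ it is solved by $\xi$, and its linearization there is the operator in \eqref{int}. By the implicit function theorem it has a locally unique solution, holomorphic in $\fm$, for $\fm$ near $\fm_0$.

The Bethe equations are the case where $\fm$ has mass $1/M$ at each point $(x_k-\frac{N'+1}2+\beta)/M$. Then $\|\fm-\fm_0\|\le CL/M$, and one box changes $\fm$ by $O(M^{-2})$. All the statements follow by first order Taylor expansion.
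\end{proof}

We shall use the numbers
\begin{equation}\label{z}
z_+=F(q)+s+\iota,\qquad z_-=-F(-q),\qquad \theta=z_+^2+z_-^2+\iota^2 .
\end{equation}
For $\iota=0$, \eqref{phi} gives $z_\pm=\pm\beta\cZ+s/(2\cZ)$.

Let $\alpha=\iota=0$. Summing \eqref{BE} gives the momentum, counted from $\pi s$:
\begin{equation}\label{mom}
k=\frac{2\pi}M\bigl(\ell N'+|Y^+|-|Y^-|\bigr).
\end{equation}
With $e_0=\frac1{2\pi}\int_{-q}^q\ve p_0'$, equation \eqref{int} turns the energy $E=\sum_k\ve_0(\mu_k)$ into
\begin{equation}\label{Ereal}
E-Me_0=\sum_k\ve(\mu_k)-M\int_{-q}^q\ve\,\hx'\,d\la .
\end{equation}
Keep $\hx$ fixed on the right-hand side. The block contributes $O(L^2/M)$, by comparison of a sum with an integral. Adding the boxes one at a time, we find $E_g=Me_0+O(1/M)$ and
\begin{equation}\label{en}
\om=E-E_g=\frac{2\pi}M\sum_{\square\in\bY}e'\Bigl(\frac{2\pi c_\square}M\Bigr)+O(L^2/M).
\end{equation}

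\section{The main results\label{S3}}

Let $\langle\cdot\rangle$ be the limit of the ground states as $M\to\infty$; its existence is also part of Proposition~\ref{size}. For $m\in\mathbb Z$ and imaginary time $\tau\ge0$ put
\[
G_0(m,\tau)=\langle\sigma^z_m(\tau)\sigma^z_0\rangle-\langle\sigma^z_0\rangle^2,\qquad
G_1(m,\tau)=(-1)^m\langle\sigma^+_m(\tau)\sigma^-_0\rangle .
\]
Then $G_s=\int e^{ikm-\om\tau}d\sS_s(k,\om)$, where the dynamical structure factor $\sS_s$ is a positive measure on $(\R/2\pi\mathbb Z)\times[0,\infty)$. We write $\psi_{s,\ell}$ for the normalized state \eqref{BE} with $\alpha=0$ and $\bY=\emptyset$.

\subsection{Long-distance asymptotics}

\begin{theorem}\label{T1}
Let $-1<\Delta<1$, $0<h<4(1+\Delta)$ and $\epsilon>0$. As $r=\sqrt{m^2+v^2\tau^2}\to\infty$,
\begin{align}
G_1(m,\tau)&=\frac{A}{r^{1/(2\cZ^2)}}\bigl(1+O(r^{-1+\epsilon})\bigr),\label{G1}\\
G_0(m,\tau)&=\frac{2\cZ^2}{\pi^2}\,\frac{v^2\tau^2-m^2}{r^4}+\frac{2B\cos(2k_Fm)}{r^{2\cZ^2}}+O\bigl(r^{-3+\epsilon}+r^{-2\cZ^2-1+\epsilon}\bigr).\label{G0}
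\end{align}
The amplitudes are the limits
\begin{equation}\label{AB}
A=\lim_{M\to\infty}\Bigl(\frac M{2\pi}\Bigr)^{1/(2\cZ^2)}|\langle\psi_{1,0}|\sigma^-_0|\psi_g\rangle|^2,\qquad
B=\lim_{M\to\infty}\Bigl(\frac M{2\pi}\Bigr)^{2\cZ^2}|\langle\psi_{0,1}|\sigma^z_0|\psi_g\rangle|^2 .
\end{equation}
(If $\cZ^2\ge3/2$ the oscillating term is absorbed by the remainder, and we set $B=0$.) One has $A>0$ always, and $B>0$ for $\Delta\ge0$.
\end{theorem}

The limits \eqref{AB} are those evaluated in \cite{FF} in terms of Fredholm determinants. For $\Delta<0$ the oscillating term is subleading. The theorem therefore gives the true leading behavior of both functions in every case.

\subsection{Edge singularities}

Suppose that $e''(0)\ne0$ and let $\iota$ be its sign. Since $e''(0)$ is analytic in $q$ and positive for small $q$, this excludes at most a discrete set of fields. For small $k>0$ define $\la_*$ by $p(\la_*)=k_F-\iota k$. With $F$ as in \eqref{F} at $\beta=0$, put
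\[
\om_-(k)=|\ve(\la_*)|,\qquad \gamma_s(k)=\bigl(F(q)+s+\iota\bigr)^2+F(-q)^2 .
\]

\begin{theorem}\label{T2}
Let $\Delta$ and $h$ be as above, with $D$ rational and $e''(0)\neq0$. There is $k_0>0$ such that, for $s=0,1$, the measure $\sS_s$ vanishes on $\{0<k<k_0,\ \om<\om_-(k)\}$. For every $0<k<k_0$ there is a constant $0<C_s(k)<\infty$ such that, as $\delta\to0$,
\begin{equation}\label{edge}
\sS_s\bigl\{(k',\om):\ |k'-k|\le\delta,\ \om\le\om_-(k')+\delta\bigr\}\sim C_s(k)\,\delta^{1+\gamma_s(k)} .
\end{equation}
\end{theorem}

This is the integrated form of the law $\sS_s(k,\om)\propto(\om-\om_-(k))^{\gamma_s(k)-1}$ of \cite{PWA,IG,Dyn}. The constant is given in \eqref{Cs}. For irrational $D$ the momenta $2\ell k_F$ are dense, and no true edge is expected.

\subsection{Low-lying spectrum}

Both theorems rely on the following one.

\begin{theorem}\label{T3}
Let $\om_1<h/2$. For large $M$, the spectral subspace $\{H\le E_g+\om_1\}$ has an orthogonal basis of Bethe vectors whose roots are real, distinct and bounded. Their counting functions tend to $\xi$, uniformly on this basis.
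\end{theorem}

\section{Reality of the Bethe roots at low energy\label{S4}}

\subsection{Baxter's equation}

Consider a sector with any number $N'$ of down spins. For generic inhomogeneities and twist, the Bethe vectors form a basis and the transfer matrix has simple spectrum \cite{TV}. This holds for every $\zeta$: at $\kappa=0$ one may put the roots on any $N'$ of the $M$ zeros of the vacuum eigenvalue $a(\la)$, and these solutions are non-degenerate with distinct eigenvalues.

Choose generic real inhomogeneities and a generic twist with $|\kappa|=1$. The transfer matrices are normal, so the basis is orthogonal. The set of roots is invariant under complex conjugation, because at generic twist the eigenvalue determines the roots (compare \cite{Vla}).

Now let the parameters tend to those of \eqref{H} along a subsequence. We obtain an orthonormal eigenbasis of $H$. Each of its vectors has a transfer matrix eigenvalue $\Lambda$ and a self-conjugate multiset of $N'$ roots $\mu_k\in(\mathbb C/i\pi\mathbb Z)\cup\{\pm\infty\}$, with
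\begin{equation}\label{TQ}
\Lambda(\la)Q(\la)=d(\la)Q(\la-i\zeta)\bigl(1+\fa(\la)\bigr),\qquad \fa(\la)=\frac{a(\la)Q(\la+i\zeta)}{d(\la)Q(\la-i\zeta)} .
\end{equation}
Here $a(\la)=\sinh^M(\la-i\zeta/2)$, $d(\la)=\sinh^M(\la+i\zeta/2)$ and $Q(\la)=\prod_k\sinh(\la-\mu_k)$. An infinite root contributes a factor $e^{\mp\la}$ to $Q$. The function $\Lambda$ is real on $\R$. Writing $\la=x+iy$, the trace identity for $H$ reads
\begin{equation}\label{trace}
E=hN'+2\sin\zeta\;\partial_y\log|\Lambda/d|\,(i\zeta/2).
\end{equation}

\begin{lemma}\label{unit}
For real $x$, put $\cL_0(x)=\log|1+\fa(x)|$ and $\cL_1(x)=\log|1+\fa(x+i\zeta/2)|$. Then $\cL_0\le\log2$ and $\cL_1\le\log 2$. Moreover $|\cL_1(x)|\le C(C|x|)^M$ for small $x$.
\end{lemma}

\begin{proof}
Self-conjugacy gives $|\fa|=1$ on $\R$, and $\cL_1=\log|\Lambda/d|(x+i\zeta/2)$. Thus $e^{\cL_1}$ is the modulus of an eigenvalue of $t=\operatorname{tr}(R_M\cdots R_1)$, where $R_j=R_j(x)$ is the normalized $R$-matrix. It is unitary for real $x$, so $\|t\|\le2$.

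Next, $tt^*$ is the trace of the composition of the maps $X\mapsto R_jXR_j^*$ on $2\times2$ auxiliary matrices. Each map fixes the identity. At $x=0$, where $R_j$ is a permutation, it sends every $X$ to an operator multiple of the identity. Hence it is $O(x)$ on the three-dimensional quotient, and $\|tt^*-1\|\le3(C|x|)^M$.
\end{proof}

\subsection{An identity for the energy}

Write $\ve=\ve_+-\ve_-$ on $\R$, with $\ve_\pm\ge0$, and put $g=h-\ve_+$. Then $0<g\le h$, and $g=h$ on $[-q,q]$.

Let $\cP>0$ be the harmonic function on the strip $0<y<\zeta/2$ with boundary data $\ve_-$ at the bottom and $2\pi\sin\zeta\,\delta(x)$ at the top. Extend it evenly to $|y|<\zeta/2$, and by zero to the rest of $\mathbb C/i\pi\mathbb Z$. Let $\sw_0$ and $\sw_1$ be its inward normal derivatives at the bottom and at the top. Both decay exponentially. The function $\sw_0$ has logarithmic singularities at $\pm q$, and $0\le\sw_1\le C/x^2$. Finally put
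\[
\cG(\mu)=\frac1{2\pi}\log\Bigl|\frac{\sinh(\mu+i\zeta)\sinh(\mu-i\zeta)}{\sinh^2\mu}\Bigr|,\qquad
\cV(\mu)=h-\int_\R\cG(\mu-x)\,\sw_0(x)\,dx .
\]

\begin{lemma}\label{pos}
One has $\sw_0\ge0$. The function $\cV$ is continuous, equals $\ve_+$ on $\R$ and tends to $h$ at $\pm\infty$. It is positive off $[-q,q]$, and $\cV\ge h/2$ for $\zeta/2\le|y|\le\pi/2$.
\end{lemma}

\begin{proof}
Let $\zeta'=\pi-\zeta$, and denote Fourier transforms by a tilde. Equation \eqref{int} says that $g=2p_0'\sin\zeta-\ve_--K*\ve_-/2\pi$ on $\R$. With
\[
\Phi(t)=2\pi\sin\zeta-\cosh(t\zeta/2)\,\widetilde{\ve_-}(t),
\]
the standard transforms of $p_0'$ and $K$ give
\[
\widetilde g=\frac{2\sinh(t\zeta'/2)}{\sinh(t\pi/2)}\Phi,\qquad
\widetilde{\sw_0}=\frac{t}{\sinh(t\zeta/2)}\Phi,\qquad
\widetilde\cG=\frac{2\sinh(t\zeta/2)\sinh(t\zeta'/2)}{t\sinh(t\pi/2)} .
\]
Hence $\cG*\sw_0=g$ on $\R$, and
\[
\widetilde{\sw_0}=\tfrac12\bigl(t\coth(t\zeta/2)+t\coth(t\zeta'/2)\bigr)\widetilde g .
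\]
The multiplier $t\coth(tb)$ gives the outward normal derivative of the harmonic extension to a strip of width $b$, with zero data on the other side. This derivative is non-negative where $g$ attains its positive maximum. So $\sw_0\ge0$ on $(-q,q)$. For $|x|>q$ we have $\sw_0\ge0$ because $\cP\geq0$ vanishes there.

It follows that $\cG*\sw_0$ is subharmonic for $0<y<\pi$. It tends to zero at infinity and has boundary values $g\le h$, so it is smaller than $h$ in this strip.

On the line $y=\zeta/2$ the kernel is $\frac1{2\pi}\log|\sinh(x+3i\zeta/2)/\sinh(x+i\zeta/2)|$. If $\zeta\ge\pi/2$ it is non-positive. If $\zeta<\pi/2$ its transform is $\widetilde\cG$ times $\sinh(t(\pi/2-\zeta))/(2\sinh(t\zeta'/2))$, which is the transform of a positive function of mass less than $1/2$. In both cases $\cG*\sw_0\le h/2$ on this line. The maximum principle for $\zeta/2\le y\le\pi-\zeta/2$ gives the last claim.
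\end{proof}

\begin{prop}\label{ident}
Every vector of the basis satisfies
\begin{equation}\label{id}
E-Me_0=\sum_k\cV(\mu_k)+\sum_{\Lambda(\nu)=0}\cP(\nu)-\frac1\pi\int_\R(\cL_0\sw_0+\cL_1\sw_1)\,dx .
\end{equation}
\end{prop}

\begin{proof}
Apply Green's formula to $\cP$ and $f=\log|\Lambda/d|$ in the strip $0<y<\zeta/2$. Real zeros of $\Lambda$ count with weight one half. Away from them, $\partial_yf=-Mp_0'/2$ on $\R$. On the top line $f=\cL_1$, which vanishes to high order at the singularity of $\cP$. Since the zeros of $\Lambda$ are symmetric under conjugation, we get
\[
\sum_{\Lambda(\nu)=0}\cP(\nu)=\frac M{2\pi}\int\ve_-p_0'+\frac1\pi\int f\,\sw_0+\frac1\pi\int\cL_1\sw_1+2\sin\zeta\;\partial_yf(i\zeta/2).
\]
The first term on the right is $-Me_0$, and the last is $E-hN'$ by \eqref{trace}. By \eqref{TQ}, $f(x)=\cL_0(x)+\pi\sum_k\cG(x-\mu_k)$ on $\R$. This gives \eqref{id}.
\end{proof}

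\subsection{Proof of Theorem~\ref{T3}}

Take any sequence of basis vectors with $E\le E_g+\om_1$ and $M\to\infty$. It suffices to prove the conclusions along a subsequence.

By Lemma~\ref{unit} the integral in \eqref{id} is bounded above, so both sums are bounded. Hence the number of roots outside any fixed neighborhood of $[-q,q]$ is bounded. We may assume that $M^{-1}\sum_k\delta_{\mu_k}$ tends to a measure $\rho_*$ on $[-q,q]$.

Write $\fa=\fa_1\fa_2$, where $\fa_2$ collects the boundedly many roots outside a small fixed neighborhood of $[-q,q]$. We may assume that $\fa_2$ has a finite non-zero limit almost everywhere on the lines $y=0$ and $y=\zeta/2$. Locally uniformly for $0\le y\le\zeta/2$,
\[
\limsup\frac1M\log|\fa_1(\la)|\le V(\la)=\log|e^{ip_0(\la)}|+\int\log\Bigl|\frac{\sinh(\la-\mu+i\zeta)}{\sinh(\la-\mu-i\zeta)}\Bigr|\,d\rho_*(\mu).
\]

We claim that $V<0$ in the open strip and almost everywhere on its top line, and that $\partial_yV<0$ on $\R$. If $\zeta\ge\pi/2$, the integrand is non-positive and the first term has these properties. If $\zeta<\pi/2$, then $V$ is a true limit, and it is harmonic near the closed strip except at $i\zeta/2$, where it tends to $-\infty$. It is bounded above and vanishes on $\R$. On the top line $V\le0$, because $|\fa|\le3$ there. Its zeros on that line are isolated, by analyticity. The maximum principle and Hopf's lemma give the claim.

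Consequently $\limsup\cL_1\le0$ almost everywhere. Lemma~\ref{unit} and Fatou's lemma give $\limsup\int\cL_1\sw_1\le0$. On $\R$ we have $\fa_1=e^{iM\varphi_M}$, where $\varphi_M'\to\varphi'=-\partial_yV>0$ locally uniformly. So $\fa$ becomes equidistributed on the unit circle. The function $\log|1+w|$ has mean zero on the circle and is a decreasing limit of continuous functions. Therefore $\limsup\int\cL_0\sw_0\le0$.

Identity \eqref{id} now gives $\sum_k\cV(\mu_k)\le\om_1+o(1)$. By Lemma~\ref{pos}, all roots stay in a compact subset of the open strip $|y|<\zeta/2$.

Let $\mu$ be a root with the largest imaginary part. Each $\mu-\mu_k-i\zeta$ has imaginary part in $[-\zeta,-c]$. Hence $\fa(\mu)=-1$ by \eqref{TQ}, and $\fa_2(\mu)$ is bounded. Since $V<0$ in the open strip, this forces $\operatorname{Im}\mu\to0$. Thus all roots approach $\R$, and $M^{-1}\log\fa\to i\varphi$ uniformly near any compact real interval. As $\varphi'>0$, the zeros of $1+\fa$ there are real and simple. By \eqref{TQ} the roots are real and distinct.

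Each zero of $1+\fa$ in $(-q,q)$ is a root or a zero of $\Lambda$. There are $o(M)$ zeros of the second kind, since $\sum\ve_-(\nu)$ is bounded. Thus $\rho_*$ has density $\varphi'/2\pi$ on $[-q,q]$. Together with $\varphi'=p_0'-K*\rho_*$, this gives $\varphi'=p'$, that is $\hx\to\xi$.

The normalized Gaudin determinant tends to $\det(I+K/2\pi)\ne0$. So the Bethe vector with these roots is non-zero, and the basis vector is proportional to it by continuity. Conversely, a non-degenerate real solution deforms to generic parameters, so its vector occurs exactly once in the basis. \qed

\begin{cor}\label{window}
For $\om_1$ small enough, the basis vectors with $N+s$ roots and $\om\le\om_1$ are states \eqref{BE} with $\alpha=0$, $\ell=o(M)$ and $|\bY|\le C(M\om+C)$. Those with $|\ell|>\log^2M$ have total weight $O(M^{-\infty})$ in $\sigma_0^z\psi_g$ and in $\sigma_0^-\psi_g$.
\end{cor}

\begin{proof}
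By the proof above there are $o(M)$ particles and holes, all close to $\pm q$. So the integers have the form \eqref{BE} with $\ell=o(M)$. In \eqref{Ereal} the block contributes at least $-C/M$, because $\ve<0$ exactly on $(-q,q)$. Each box contributes at least $c/M$. This bounds $|\bY|$.

The next conserved charge $I$ is a Hermitian sum of three-site operators, with eigenvalues $\sum_k\ve_0'(\mu_k)$ and $I\psi_g=0$. Differentiating \eqref{int} twice gives $\int_{-q}^qZ\ve_0''=2\cZ\ve'(q)>0$. By \eqref{n} the eigenvalue has modulus at least $c|\ell|-C$. For a one-site operator $O$ and small fixed $|u|$, the commutator expansion gives
\[
\|e^{uI}O\psi_g\|=\|e^{uI}Oe^{-uI}\psi_g\|\le C .
\]
The claim follows from Chebyshev's inequality.
\end{proof}

\section{Uniform estimates for the form factors\label{S5}}

\subsection{Representation of the scalar products}

We start from the exact finite-size formulas of \cite[Propositions 4.1, 4.2 and \S\S5.1, 6.1]{FF}. Put $F_j=\hF(\la_j)$ and $y_j=j-F_j$. The function $M\hx-\beta+\frac{N'+1}2$ sends $\mu_k$ to $x_k$ and $\la_j$ to $y_j$. In the Cauchy determinant of \cite{FF}, write each $\sinh(\la-\mu)$ as $\hx(\la)-\hx(\mu)$ times a holomorphic function without zeros. The normalized scalar products then have modulus $|\cF|$ for real $\alpha$, where
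\begin{gather}
\cF=M^{-s/2}\,\cD\,e^{\Sigma}\,\cS,\qquad
\cD=\frac{\prod_{i<j}(x_j-x_i)\prod_{i<j}(y_j-y_i)}{\prod_{k,j}(x_k-y_j)}\prod_{j=1}^N\frac{\sin\pi F_j}\pi,\label{FF}\\
\cS=\Bigl(\frac{\sin\pi\alpha}{\sin\pi\hF(-q)}\Bigr)^{1-s}\det\Bigl[I+\frac{U}{2\pi i}\Bigr],\qquad
U(w,w')=\frac{f(w)}{f(w+i\zeta)}\,\frac{\mathcal K(w,w')}{1-e^{2\pi i\hF(w)}} .\label{SS}
\end{gather}
Here $f(w)=\prod_k\sinh(w-\mu_k)/\prod_j\sinh(w-\la_j)$. The kernel $\mathcal K$ depends only on $s$ and $\kappa$, and is holomorphic near $[-q,q]^2$. The operator $U$ acts on a contour that encloses the $\la_j$ and no other singularity.

The exponent $\Sigma$ is the sum of three terms: a polynomial of degree two in $\fn$ with holomorphic kernels, the sum $\frac12\sum_j\log(\hx'/\hx_g')(\la_j)$, and $-\frac12$ times the logarithms of the two normalized Gaudin determinants. By Lemma~\ref{roots}, $|\Sigma|\le CL^2$, and the dressing changes $\Sigma$ by $O(L^2|\bY|/M)$.

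Although $\cS$ may have poles, $\cF$ is holomorphic in $\alpha$: it is a scalar product of Bethe vectors times a holomorphic function without zeros. By \cite[\S4]{FF}, the weight of a state other than $\psi_g$ in the finite-size structure factor $\sS_s^M$ is
\begin{equation}\label{weight}
|\cF|^2\quad(s=1),\qquad \frac4{\pi^2}\sin^2\frac k2\;|\partial_\alpha\cF|^2\quad(s=0),
\end{equation}
evaluated at $\alpha=0$.

\subsection{Dressing by particles and holes}

Let $R_Y(z)=\prod_{\square\in Y}(z+c_\square)/h_\square$, where $h_\square$ is the hook length. The Cauchy identity for Schur functions gives
\begin{equation}\label{cauchy}
\sum_Y|R_Y(z)|^2u^{|Y|}=(1-u)^{-|z|^2}.
\end{equation}
This is the normalization of the $z$-measures \cite{BO}, and it is the summation formula used in \cite{Sum}.

Fix a reference state, with $k_*$ in a compact set of small positive numbers if $\iota\ne0$. Let $\cF_\bY$ be the function \eqref{FF} for its dressing by $\bY$. A superscript $0$ denotes the value of \eqref{z} at $\alpha=0$. Put
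\[
\eta=\log^{-3}M,\qquad \Upsilon=e^{CL^2(\log\log M)^2},\qquad
\bar R_\bY=\prod_\pm\bigl|R_{Y^\pm}\bigl(z^0_\pm+i\log^{-1/2}M\bigr)\bigr| .
\]

\begin{prop}\label{dress}
Fix $0<c_0<1/2$. Let $M^{-1/2}\le\vk\le M^{-c_0}$, $|\ell|\le\log^2M$, $|\bY|\le\vk M$ and $|\alpha|\le\eta/2$. Then
\begin{equation}\label{main}
|\cF_\emptyset|\le\Upsilon M^{-\theta^0/2},\qquad
\bigl|\cF_\bY-\cF_\emptyset R_{Y^+}(z_+)R_{Y^-}(z_-)\bigr|\le\vk\,\Upsilon M^{-\theta^0/2}\bar R_\bY .
\end{equation}
\end{prop}

\begin{proof}
We first work on the circle $|\alpha|=\eta$ with $b=|\operatorname{Im}\alpha|>0$. For real $\alpha$ the function $\hF$ is real on $\R$. Also $\partial_\alpha\hF=Z+o(1)$ and $\hF'=O(L)$. Hence $|\operatorname{Im}\hF|\ge cb$ at $-q$ and within distance $\varrho=cb/L$ of $[\la_1,\la_N]$. Let $n_0$ be the number of boxes of $\bY$ with content zero.

\smallskip\noindent\emph{1. The reference state.}
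Put $s'=s+\iota$, $u_{ij}=(F_j-F_i)/(j-i)$ and
\[
g_j(w)=\frac{\Gamma(j)}{\Gamma(j+w)}e^{w\Gamma'(j)/\Gamma(j)}=\prod_{n\ge j}\Bigl(1+\frac wn\Bigr)e^{-w/n}.
\]
Consider $\cD$ for the block $\{1,\dots,N+s'\}$. The reflection formula gives
\[
\prod_k(k-y_j)=\pm\pi^{-1}\sin(\pi F_j)\,\Gamma(y_j)\,\Gamma(N+s'+1-y_j).
\]
Moreover $\sum_{i<j}u_{ij}=\sum_jF_j\bigl(\frac{\Gamma'}{\Gamma}(j)-\frac{\Gamma'}{\Gamma}(N+1-j)\bigr)$. Therefore
\begin{equation}\label{block}
\cD_{\rm block}=\pm c_NN^{s'^2/2}\prod_jg_j(-F_j)\,g_{N+1-j}(F_j+s')\prod_{i<j}(1-u_{ij})e^{u_{ij}},
\end{equation}
where $c_N$ has a non-zero limit by Stirling's formula.

Let $|w|\le CL$. Then $\log g_j(w)=-w^2/2j+O(L^3/j^2)$ for $j\ge C'L$, and $|g_j(w)|\le e^{CL\log L}$ for smaller $j$. Since $u_{ij}=O(L/M)$, the last product in \eqref{block} is $e^{O(L^2)}$.

Put $P(x)=\prod_j(x-y_j)$. A hole or a particle multiplies \eqref{block} by
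\[
\pm\Bigl(P(x_*)\Big/\prod_{k\ne x_*}(x_*-k)\Bigr)^\iota ,
\]
where $k$ runs over the block. This is at most $e^{CL\log L}M^{-\iota s'}$. To see it, bound the $O(L)$ factors nearest to $x_*$ separately; for the others, $\sum_jF_j/(x_*-j)$ is a principal value sum of size $O(L)$.

Since $s=s^2$, the powers of $M$ combine to
\[
|M^{-s/2}\cD_{\rm ref}|\le e^{CL^2\log L}M^{-\theta^0/2}.
\]
This bound holds whenever $\hF$ is replaced by a function within $C\eta$ of $F$ in $C^1$ norm. As $\cD_{\rm ref}$ is holomorphic in the $F_j$, the Schwarz lemma applies. The change of $\hF$ caused by the dressing alters $M^{-s/2}\cD_{\rm ref}$ by at most $C\vk/\eta$ times this bound.

\smallskip\noindent\emph{2. The boxes.}
Keep the $y_j$ fixed. By Weyl's dimension formula, the dressing multiplies the Vandermonde determinant of the $x_k$ by
\[
e^{O(\vk)}\prod_{\square\in\bY}\frac{N+s'+c_\square}{h_\square}.
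\]
The factor $e^{O(\vk)}$ accounts for the interaction of the two ends with each other and with $x_*$. A box of $Y^+$, at $x=N+s'+c_\square$, also contributes
\[
\frac{P(x)}{P(x+1)}=\frac{F_N+s'+c_\square}{x+F_1}\prod_{j<N}\Bigl(1+\frac{F_j-F_{j+1}}{x+1-y_{j+1}}\Bigr).
\]
The boxes of $Y^-$ are treated in the same way. Here $F_j-F_{j+1}=O(L/M)$. The denominators are at least $cb$ in modulus, and the $y_j$ have spacing $1+o(1)$. Hence
\[
\cD=\cD_{\rm ref}\,R_{Y^+}(\hat z_+)R_{Y^-}(\hat z_-)\,T,\qquad |T-1|\le e^{\mathcal E}-1,
\]
where $\hat z_+=F_N+s'$ and $\hat z_-=-F_1$ equal $z_\pm+O(\vk)$, and
\[
\mathcal E=C\vk L\log M+C\vk M\log\bigl(1+L/(Mb)\bigr).
\]

\smallskip\noindent\emph{3. A majorant.}
Let $|\hat z-z^0|\le C\eta$, and put $t=z^0+c_\square$. The ratio $|\hat z+c_\square|^2/(t^2+1/\log M)$ is at most $1+C\eta/(|t|+\log^{-1/2}M)$. If $|t|\le1/2$ it is at most $1-1/\log M$. No diagonal has more than $n_0$ boxes, and the diagonals with $|t|\le1/2$ contain at least $n_0-CL$ boxes in all. Thus
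\begin{equation}\label{maj}
|R_{Y^+}(\hat z_+)R_{Y^-}(\hat z_-)|\le e^{CL-n_0/(4\log M)}\bar R_\bY
\qquad\text{whenever } |\hat z_\pm-z_\pm^0|\le C\eta .
\end{equation}
By Cauchy's estimate, replacing $\hat z_\pm$ by $z_\pm$ costs at most $C\vk/\eta$ times this bound.

\smallskip\noindent\emph{4. The Fredholm determinant.}
Take the contour at distance $\varrho$ from $[\la_1,\la_N]$. Apart from at most two roots, the $\mu_k$ can be paired with the $\la_j$ at distances at most $C(L+Y_j)/M$, where $Y_j$ is the length of the corresponding row of $\bY$, or zero. So on the contour
\[
|f(w)|\le\frac C{\varrho^2}\prod_j\Bigl(1+\frac{CL}{M|w-\la_j|}\Bigr)\Bigl(1+\frac{CY_j}{M|w-\la_j|}\Bigr).
\]
At most $n_0$ rows are longer than $n_0$. Also $f(w+i\zeta)=e^{O(L)}$ and $|1-e^{2\pi i\hF}|\ge cb$. Therefore the multiplier of $\mathcal K$ in \eqref{SS} is at most $e^X$, where
\[
X=CL\log(L/b)+C\Xi,\qquad \Xi=\min\bigl(\vk L/b,\ n_0\log(M/b)\bigr).
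\]
The singular values of $\mathcal K$ decay geometrically, as one sees by expanding it in Chebyshev polynomials. Hence $|\cS|\le e^{CX^2}$.

If $b\ge\vk\log^{10}M$, then $\Xi\le1$. The dressing moves the roots by $O(\vk)$ in total, and they stay at distance at least $\varrho/2$ from the contour. It therefore changes the multiplier and the prefactor in \eqref{SS} by factors $1+O(\vk/\varrho)$. By Cauchy's estimate it changes $\cS$ by at most $(\vk/\varrho)e^{CX^2}$.

\smallskip\noindent\emph{5. Return to the real axis.}
Let $\Psi(\alpha)$ be the difference in \eqref{main}. Steps 1--4 give
\[
\log|\Psi|\le\log\bigl(\vk M^{-\theta^0/2}\bar R_\bY\bigr)-\frac{n_0}{4\log M}+CL^2\log^2\frac Lb+\mathcal E+C\,\Xi^2 .
\]
For $b\ge\vk\log^{10}M$ this follows from the difference estimates. For smaller $b$ it follows by bounding the two terms of $\Psi$ separately, since then $\vk/b\ge\log^{-10}M$.

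On the circle, the mean of $\log^2(L/b)$ is $O((\log\log M)^2)$ and the mean of $\mathcal E$ is $o(1)$. The mean of $\Xi^2$ is at most $1+\vk n_0\log^8M$. Indeed, for $b\ge M^{-2}$ bound $\Xi^2$ by the product of the two arguments of the minimum, and for $b<M^{-2}$ use $n_0^2\le2M$. The term $\vk n_0\log^8M$ is absorbed by $-n_0/(4\log M)$.

Since $\log|\Psi|$ is subharmonic, the Poisson formula gives the second bound of \eqref{main} for $|\alpha|\le\eta/2$. The first follows in the same way from steps 1 and 4.
\end{proof}

By Cauchy's estimate, \eqref{main} also holds for the $\alpha$-derivatives at $0$, after enlarging $C$ in $\Upsilon$. By \eqref{cauchy} with $u=e^{-1/\vk M}$,
\[
\sum_{|\bY|\le\vk M}\bar R_\bY^2\le C(2\vk M)^{\theta^0-\iota^2}.
\]
Together with \eqref{maj} and \eqref{weight}, this proves the following.

\begin{cor}\label{tv}
The dressings of a reference state with $|\bY|\le\vk M$ have total weight at most $\Upsilon\vk^{\theta^0-\iota^2}M^{-\iota^2}$. Replacing $\cF_\bY$ by $\cF_\emptyset R_{Y^+}(z_+)R_{Y^-}(z_-)$ changes the weights, in total variation, by at most $\vk$ times this bound. For $s=\ell=\iota=0$ both bounds gain a factor $\vk^2$.
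\end{cor}

\section{Thermodynamic limit of local expectation values\label{S6}}

\begin{prop}\label{size}
Let $O$ be a product of matrix units on $n$ consecutive sites, or any operator of norm at most one on these sites. Its expectation $\langle O\rangle_{M,N}$ in $\psi_g$ has a limit $\langle O\rangle$ as $M\to\infty$ and $N/M\to D$. For $N/M$ near $D$,
\[
|\langle O\rangle_{M,N}-\langle O\rangle|\le Cn^{12}\bigl(M^{-1}+|N/M-D|\bigr).
\]
\end{prop}

\begin{proof}
We first obtain an analytic representation with very poor bounds, and then improve it by using $|\langle O\rangle_{M,N}|\le1$.

Give the first $n$ sites distinct inhomogeneities $\nu_i$ near the homogeneous value $-i\zeta/2$. The finite-size calculation of Kitanine, Maillet and Terras \cite[\S\S3--5]{KMT} expresses the normalized expectation of a product of matrix units as a sum of at most $e^{Cn^2}$ terms
\begin{equation}\label{multi}
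\sum_{j_1,\dots,j_l=1}^N\mathcal R(\la_{j_1},\dots,\la_{j_l})\,
\det_{1\le a,b\le l}\frac{\rho(\la_{j_a},\nu_{i_b})}{M\hx_g'(\la_{j_a})},\qquad l\le n .
\end{equation}
Here $\rho(\cdot,\nu)$ solves the Gaudin system
\[
\rho(\la,\nu)+\frac1{2\pi M}\sum_j\frac{K(\la-\la_j)}{\hx_g'(\la_j)}\rho(\la_j,\nu)=\frac{p_0'(\la-\nu-i\zeta/2)}{2\pi}.
\]
The function $\mathcal R$ does not depend on $M$ or $N$. It is a product of $O(n^2)$ hyperbolic sines and their inverses. After cancellations, the arguments in its denominator are among
\[
\nu_i-\nu_j,\quad \nu_i-\nu_j\pm i\zeta,\quad \la_a-\la_b\pm i\zeta,\quad \la_a-\nu_i,\quad \la_a-\nu_i-i\zeta .
\]
The argument $\la_a-\nu_i+i\zeta$ does not occur, because $d(\nu_i)=0$ removes the terms of the action formulas \cite[\S3.2]{KMT} that would produce it.

Take $\nu_i=-i\zeta/2+u\,i/n$, where the last $i$ is the site index, and average over a small fixed circle $|u|=u_0$. The normalized expectation is holomorphic in $u$, so the average is its homogeneous value. The inhomogeneities perturb $p_0$ in \eqref{fix} by $\epsilon=1/M$ times a function of size $O(n)$. Each sum in \eqref{multi} is an application of the functional $\fm$.

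Put $J=n^3$. Since $O$ is a combination of $4^n$ products of matrix units, we conclude that $\langle O\rangle_{M,N}=\Psi(\fm,1/M)$. The function $\Psi(\fm,\epsilon)$ is holomorphic and bounded by $e^{CJ}$ for $\|\fm-\fm_0\|<c$ and $|\epsilon|<c/n$.

Put $\delta=N/M$. The Euler--Maclaurin formula for the midpoint rule gives
\[
\fm[f]=\int_{-\delta/2}^{\delta/2}f+\sum_{j=1}^J\frac{B_{2j}(1/2)}{(2j)!}\,\epsilon^{2j}\bigl[f^{(2j-1)}\bigr]_{-\delta/2}^{\delta/2}+O\bigl((CJ\epsilon)^{2J}\|f\|\bigr).
\]
Without its remainder, this functional is holomorphic and close to $\fm_0$ for complex $|\epsilon|<c/J$ and $|\delta-D|<c$. Insert it in $\Psi$, and let $\Pi(\epsilon,\delta)$ be the Taylor polynomial of degree $J$ at $(0,D)$. With $w=J/M+|N/M-D|$, we get
\begin{equation}\label{poly}
|\langle O\rangle_{M,N}-\Pi(1/M,N/M)|\le(Cw)^J\le Cw\qquad\text{if }Cw\le1 .
\end{equation}

Consider the rectangle $0\le\epsilon\le\epsilon_0=c_1J^{-2}$, $|\delta-D|\le c_2$, with $c_1\ll c_2\ll1$. By \eqref{poly}, $|\Pi|\le2$ at all points $(1/M,N/M)$ of the rectangle. Every point of the rectangle is within $C\epsilon_0^2$ in $\epsilon$, and within $\epsilon_0$ in $\delta$, of such a point. Let $\|\cdot\|$ be the supremum norm on the rectangle. Markov's inequality for polynomials gives
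\[
\|\partial_\epsilon\Pi\|\le2J^2\|\Pi\|/\epsilon_0,\qquad \|\partial_\delta\Pi\|\le J^2\|\Pi\|/c_2 .
\]
Hence $\|\Pi\|\le2+\|\Pi\|/2$, and the gradient of $\Pi$ is $O(J^4)$. The proposition follows with $\langle O\rangle=\Pi(0,D)$. For $1/M>\epsilon_0$ it is trivial.
\end{proof}

\begin{cor}\label{transfer}
Let $f(k,\om)$ be smooth, with $\om$ in a fixed bounded set on its support and with derivatives of order $j$ bounded by $C_jr^j$. For $N=DM+O(1)$,
\[
\int f\,d\sS_s=\int f\,d\sS_s^M+O(r^C/M)+O(r^{-\infty}).
\]
\end{cor}

\begin{proof}
Write both integrals in terms of real-time correlation functions. The Fourier transform of $f$ is negligible for $|m|+|t|>r^2$. For smaller $|m|+|t|$, the Lieb--Robinson bound \cite{LR} replaces the product of the two spin operators by an operator on $O(r^2)$ sites, with an exponentially small error. Apply Proposition~\ref{size}.
\end{proof}

\section{Summation of the form factors\label{S7}}

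By \eqref{cauchy}, for real bounded $z$,
\begin{equation}\label{level}
\sum_{|Y|\le n}R_Y(z)^2=\frac{\Gamma(n+1+z^2)}{n!\,\Gamma(1+z^2)}=\frac{n^{z^2}}{\Gamma(1+z^2)}\bigl(1+O(1/n)\bigr).
\end{equation}
So in the variable $p=2\pi|Y|/M$, the weights $(2\pi/M)^{z^2}R_Y(z)^2$ approximate the measure
\[
d\nu_z(p)=\frac{d(p^{z^2})}{\Gamma(1+z^2)},\qquad \int_0^\infty e^{-wp}\,d\nu_z(p)=w^{-z^2}.
\]

\subsection{Proof of Theorem~\ref{T1}}

Put $\vk=r^{-1+\epsilon}$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We first show that
\begin{equation}\label{low}
G_s(m,\tau)=\int e^{ikm-\om\tau}\chi(\om/\vk)\,d\sS_s+O(r^{-\infty}).
\end{equation}
This is clear if $v\tau\ge|m|$. Otherwise we argue as in \cite{HK}. The function $f(\om)=e^{-\om\tau}(1-\chi(\om/\vk))$ is supported on positive energies. So the omitted part is the pairing of its Fourier transform $\widetilde f(t)$ with the expectation of the commutator of the two spin operators. For $|t|\le c|m|$ this commutator and its time derivative are exponentially small \cite{LR}. For larger $t$ we use $|\widetilde f(t)|\le C_j|t|^{-1}(\vk|t|)^{-j}$. This proves \eqref{low}.

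Let $r^{a_0}\le M\le r^a$, where $a_0$ is a large constant and $a>a_0$ is arbitrary but fixed. By Corollary~\ref{transfer} we may replace $\sS_s$ by $\sS^M_s$ in \eqref{low}. Here the integrand is cut off smoothly for $\om<-1/r$, where neither measure has mass. By Corollary~\ref{window}, only the states with $|\ell|\le\log^2M$ and $|\bY|\le C\vk M$ matter.

Corollary~\ref{tv} applies with $\iota=0$, with $\theta^0=2\ell^2\cZ^2+s/(2\cZ^2)$ and with $\Upsilon=r^{o(1)L^2}$. The bounds for the different $\ell$ are therefore summable, and dominated by the smallest $|\ell|$. With $p_\pm=2\pi|Y^\pm|/M$, formulas \eqref{mom} and \eqref{en} give
\[
k=2\ell k_F+p_+-p_-+O(L/M),\qquad \om=v(p_++p_-)+O(\vk^2).
\]
Dropping these errors changes the integrand by $O(r\vk^2)$. Let $A_M$ and $B_M$ be the finite-size quantities in \eqref{AB}. They are at most $r^{o(1)}$ by \eqref{main}.

\smallskip\noindent\emph{Transverse function.}
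Put $\theta_1=1/(2\cZ^2)$. By \eqref{Z}, the classes $\ell\ne0$ contribute $O(r^{-\theta_1-1+C\epsilon})$. By Corollary~\ref{tv} and \eqref{level}, the class $\ell=0$ contributes, up to the same error,
\[
A_M\iint e^{im(p_+-p_-)-v\tau(p_++p_-)}\chi\Bigl(\frac{v(p_++p_-)}\vk\Bigr)\,d\nu_z(p_+)\,d\nu_z(p_-),\qquad z=\frac1{2\cZ}.
\]
The cutoff can be removed at a cost $O(r^{-\infty})$, the full integral being understood by continuity from $\tau>0$. This is clear if $v\tau\ge|m|$. Otherwise put $p_\pm=P(1\pm u)$, and integrate by parts in $P$ for $|u|\geq1/4$ and in $u$ for $|u|\le1/2$. The full integral equals $|v\tau-im|^{-2z^2}$. Thus
\begin{equation}\label{AM}
G_1(m,\tau)=A_Mr^{-\theta_1}+O(r^{-\theta_1-1+C\epsilon}).
\end{equation}

The left-hand side does not depend on $M$. Taking $m=0$, $r=M^{1/a_0}$ and $a=2a_0$ gives $|A_{M'}-A_M|\le CM^{-c}$ for $M\le M'\le M^2$. So $A_M=A+O(M^{-c})$. Choosing $M=r^a$ with $a$ large, we may replace $A_M$ by $A$ in \eqref{AM}.

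\smallskip\noindent\emph{Longitudinal function.}
For $\ell=0$ we have $|\cF_\emptyset(0)|=1$ and $z_\pm=\pm\alpha\cZ$. Every non-empty diagram has $R_Y(0)=0$. So in the $\alpha$-derivative of the approximation \eqref{main}, exactly one of the two diagrams is non-empty. By \eqref{cauchy}, $\sum_{|Y|=n}R'_Y(0)^2=1/n$. By \eqref{weight}, each Fermi point thus carries the measure $\pi^{-2}\cZ^2p\,dp$. The two together give
\[
\frac{\cZ^2}{\pi^2}\bigl[(v\tau-im)^{-2}+(v\tau+im)^{-2}\bigr]+O(r^{-3+C\epsilon}).
\]

For $\ell=\pm1$, orthogonality gives $\cF_\emptyset(0)=0$, so the derivative acts on $\cF_\emptyset$ only. The computation made for $G_1$, now with $z^2=\cZ^2$, gives
\[
2B_M\cos(2k_Fm)\,r^{-2\cZ^2}+O(r^{-2\cZ^2-1+C\epsilon}).
\]
The classes $|\ell|\ge2$ contribute $O(r^{-8\cZ^2+C\epsilon})$, which is negligible by \eqref{Z}. If $2\cZ^2<3$, the argument used for $A_M$ gives $B_M=B+O(M^{-c})$.

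This proves \eqref{G0}. It also proves \eqref{G1} once we know that $A>0$. The positivity of $A$ and $B$ is shown in the appendix. \qed

\subsection{Proof of Theorem~\ref{T2}}

We need the limit of the form factor of the reference state.

\begin{lemma}\label{hard}
Let $\ell=0$. Up to sign, $(M/2\pi)^{\theta/2}\cF_\emptyset$ converges uniformly for small $\alpha$. For $\iota=0$ call the limit $\mathcal A(\alpha)$. For $\iota=\pm1$ the convergence is also locally uniform in small $k_*>0$, and the limit $\mathcal A(\alpha,k_*)$ is continuous. With $z=\alpha\cZ+s/(2\cZ)$,
\begin{equation}\label{small}
k_*^{1+\iota z}\mathcal A(\alpha,k_*)\longrightarrow\pm\frac{\mathcal A(\alpha)}{\Gamma(-\iota z)}\qquad\text{as }k_*\to0,
\end{equation}
uniformly for small $\alpha$.
\end{lemma}

\begin{proof}
Fix a non-real $\alpha$, so that the contour in \eqref{SS} can be kept fixed. By Lemma~\ref{roots}, $\Sigma$ and $\cS$ converge as $M\to\infty$. Their limits are continuous in $k_*$ and tend to those of $\iota=0$ as $k_*\to0$.

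The same is true of the block factor \eqref{block} with $s'=s$, once its power of $M$ is removed. Indeed, $g_j(w)e^{w^2/2j}=1+O(j^{-2})$, so dominated convergence applies to these factors, and what remains are Riemann sums.

The ratio of $\cD$ to this block factor is
\[
\binom{N'}{n_*}\frac{P(x_*)}{P(N'+1)}\quad(\iota=1),\qquad
\binom{N'+n_*-1}{n_*}\frac{P(N')}{P(x_*)}\quad(\iota=-1).
\]
Extend $F_j$ to all the integers $x$ involved by means of $\hx_g$, and write
\[
P(x)=\frac{\Gamma(x+F_x)}{\Gamma(x-N+F_x)}\prod_j\Bigl(1+\frac{F_j-F_x}{x-j+F_x}\Bigr).
\]
The logarithm of the last product is a Riemann sum. It converges uniformly to a continuous function of $x/M$ (compare \cite[Corollary A.1]{FF}). By the reflection and Stirling formulas, the ratio is asymptotic to $\pm n_*^{-1-\iota(F(q)+s)}$ times a continuous function of $k_*$. This function tends to $1/\Gamma(-\iota z)$ as $k_*\to0$. The power of $M$ agrees with \eqref{z}, and $F(q)+s=z+O(k_*)$.

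This proves the claims for non-real $\alpha$. As $b=|\operatorname{Im}\alpha|\to0$, the upper bounds on the normalized factors deteriorate by at most $e^{C\log^2b}$, uniformly in $M$ and $k_*$. For $\cS$ this is step 4 of Proposition~\ref{dress}, and in the products above only boundedly many factors can be as small as $cb$. By subharmonicity the normalized functions are uniformly bounded near $\alpha=0$. Vitali's theorem finishes the proof.
\end{proof}

Put $\mathcal A_1(k)=|\mathcal A(0,k)|^2$ and $\mathcal A_0(k)=4\pi^{-2}\sin^2(k/2)\,|\partial_\alpha\mathcal A(0,k)|^2$. Both are positive for small $k$, by \eqref{small}. For $s=1$ this is because $|\mathcal A(0)|^2=A>0$ and $0<z<1$ at $\alpha=0$. For $s=0$ it is because $|\mathcal A(0)|=1$ and $1/\Gamma(-\iota\alpha\cZ)$ has a simple zero.

Take $N=DM$, and consider the states with momentum $0<k'<k_0$ and energy $O(k_0)$. If $k_0$ is small, Corollary~\ref{window} applies, and \eqref{mom} forces $\ell D\in\mathbb Z$. Thus $\ell=0$ or $|\ell|\ge3$. We may assume $|\ell|\le\log^2M$.

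Suppose $\iota=1$; the other case follows by transposing the diagrams. Then $e'$ has slope at least $c>0$ near zero. Let $Y^+$ have $n$ boxes, of which $j$ lie outside its first column. Its contents, in increasing order, dominate those of a single column of $n$ boxes term by term. Their sum exceeds that of the column by at least $\sum_{a<b}Y'_aY'_b\ge nj/2$, where the $Y'_a$ are the column lengths of $Y^+$. So \eqref{en} gives
\[
\om\ge\om_-(p_+)+c\,p_+j/M+c\,p_--O(L^2/M),\qquad k'=p_+-p_-+O(L/M).
\]
The function $\om_-$ is increasing. Letting $M\to\infty$, we see that $\sS_s$ has no mass below $\om_-$.

Now take $M$ of order $\delta^{-a}$, with $a$ large and fixed. By the same inequality, a state in the set \eqref{edge} has $p_-=O(\delta)$ and $j/M=O(\delta)$. It is therefore a reference state with $k_*=k+O(\delta)$, dressed by $O(\delta M)$ boxes. There are $O(\delta M)$ possible values of $n_*$.

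From now on let $p_\pm$ refer to this dressing, and let $u=\om_-'(k)$, so that $0<u<v$. Then
\[
k'=k_*+p_+-p_-+O(\delta^2),\qquad \om-\om_-(k')=(v-u)p_++(v+u)p_-+O(\delta^2).
\]
We apply Corollary~\ref{tv} with $\vk=C\delta$.

For $|\ell|\ge3$, the exponent $z_+^2+z_-^2$ exceeds $\gamma_s(k)$ by $2\ell^2\cZ^2+2\iota\ell\cZ+O(|\ell|k_0)\ge c\ell^2$. These classes therefore contribute $o(\delta^{1+\gamma_s})$.

For $\ell=0$, Lemma~\ref{hard} and \eqref{level} reduce the sum to the integral of $\mathcal A_s(k)\,dk_*\,d\nu_{z_+}(p_+)\,d\nu_{z_-}(p_-)$ over the set \eqref{edge}. When $s=0$ we use $\cF_\emptyset(0)=0$ as before. The variation of $z_\pm$ with $k_*$ only produces a factor $M^{O(\delta)}\to1$. The result is $C_s(k)\delta^{1+\gamma_s(k)}(1+o(1))$, with
\begin{equation}\label{Cs}
C_s(k)=\frac{2\,\mathcal A_s(k)}{\Gamma(1+\gamma_s(k))\,(v-u)^{z_+^2}\,(v+u)^{z_-^2}} .
\end{equation}

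The same computation applies when $\delta$ is multiplied by $1\pm\epsilon$. Enclose the indicator function of the set between smooth functions adapted to these two sets. Corollary~\ref{transfer} then carries the result to the infinite chain, and we let $\epsilon\to0$. \qed

\section*{Conclusion}

We have shown that the particle-hole form factors of \cite{FF} determine the long-distance behavior of the two-point functions of the XXZ chain, throughout the regime $|\Delta|<1$ in a non-zero field below saturation. They also determine the edge singularities in the setting of Theorem~\ref{T2}.

Several questions are left open. The energy window of Theorem~\ref{T3} closes as $h\to0$, so zero field is not covered. Theorem~\ref{T2} concerns integrated weights, rational magnetization and small momenta. Thresholds inside the continuum, and the long-time behavior in the time-like regime, would require estimates with several particles away from the Fermi points, and with bound states above the energy $h/2$.

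\appendix
\section{Positivity of the amplitudes}

\subsection{The transverse amplitude}

We use the Lee--Yang property of the chain, which goes back to Suzuki and Fisher \cite{SF}, in the language of stable polynomials. At zero field an inequality of the following kind is known from loop representations; see \cite{Ryan}.

\begin{lemma}\label{LY}
For $m\ne0$ one has $|G_0(m,0)|\le2G_1(m,0)$.
\end{lemma}

\begin{proof}
Call a polynomial stable if it is zero, or if it has no zeros when all variables lie in the upper half-plane. Stability is preserved by products, by limits, by the operators $\partial_z+\partial_w$, and by setting a variable to zero \cite{COSW}. A form $\sum_{i<j\le4}a_{ij}x_ix_j$ with $a_{ij}\ge0$ is stable exactly when its matrix has at most one positive eigenvalue \cite[Theorem 5.3]{COSW}. Computing the determinant, this means that $\sqrt{a_{12}a_{34}}$, $\sqrt{a_{13}a_{24}}$ and $\sqrt{a_{14}a_{23}}$ satisfy the triangle inequalities.

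To an operator $X$ associate the polynomial $\sum_{I,J}X_{IJ}z^Iw^{J^c}$, where $I$ and $J$ are the sets of down spins. Products and partial traces of operators are obtained by the operations just listed, so they preserve stability.

Conjugate $H$ by $\prod_{k\ \rm even}\sigma^z_k$. The exponential of one bond term then has the polynomial
\[
z_1z_2+w_1w_2+e^{2\Delta t}\cosh(2t)\,(z_1w_2+z_2w_1)+e^{2\Delta t}\sinh(2t)\,(z_1w_1+z_2w_2).
\]
It is stable for $|\Delta|\le1$, and so are the field terms. By Trotter's formula $e^{-tH}$ is stable. Letting $t\to\infty$ and then $M\to\infty$, the reduced density matrix of the sites $0$ and $m$ is stable.

Call its diagonal entries $\rho_{ab}$. Its off-diagonal entry is $G_1(m,0)$, so
\[
\bigl|\sqrt{\rho_{00}\rho_{11}}-\sqrt{\rho_{01}\rho_{10}}\bigr|\le G_1(m,0).
\]
The sum of the two square roots is at most $1/2$, and $G_0(m,0)=4(\rho_{00}\rho_{11}-\rho_{01}\rho_{10})$.
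\end{proof}

Suppose that $A=0$. Then $A_M\le r^{-10}$ for $M=r^a$ with $a$ large. By \eqref{main}, the class $\ell=0$ then has weight $O(r^{-\theta_1-2+C\epsilon})$ in \eqref{low}. The other classes have weight $O(r^{-\theta_1-1/\theta_1+C\epsilon})$. Since $0<\theta_1<1$ by \eqref{Z}, we get $G_1(m,0)=o(m^{-2})$.

On the other hand $B\geq0$, and $\cos(2k_Fm)\le0$ for infinitely many $m$. For these, \eqref{G0} and \eqref{Z} give $G_0(m,0)\le-cm^{-2}$ when $m$ is large. This contradicts Lemma~\ref{LY}.

\subsection{The oscillating amplitude}

At $\Delta=0$ free fermions give $B=1/\pi^2$. Let $\Delta>0$, $s=0$, $\ell=1$ and $\alpha=0$. Then $F=Z$ takes its values in $(1/2,1)$, so the contour in \eqref{SS} can be kept fixed. In $\partial_\alpha\cF$ the derivative acts on $\sin\pi\alpha$. The factor \eqref{block} is of exact order $M^{-\cZ^2}$, and $\Sigma$ is bounded. It remains to show that the limit of the Fredholm determinant is not zero.

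In this case \cite{FF}
\[
\mathcal K(w,w')=i\bigl(K(w-w')-K(-q-w')\bigr),\qquad f(w)\to\exp\Bigl(-\int_{-q}^qZ(\mu)\coth(w-\mu)\,d\mu\Bigr).
\]
Denote the limit again by $f$. On $(-q,q)$ its boundary values are $|f|e^{\pm i\pi Z}$, with integrable singularities since $\cZ<1$. By \eqref{int},
\[
f(\la\pm i\zeta)=|f(\la+i\zeta)|\,e^{\pm i\pi(1-Z(\la))}.
\]
Collapse the contour onto $[-q,q]$. The determinant becomes that of $\varphi\mapsto\varphi-\mathcal T\varphi+(\mathcal T\varphi)(-q)$, where $\mathcal T$ has the positive kernel
\[
\frac1{2\pi}K(\la-\mu)\,\Bigl|\frac{f(\mu)}{f(\mu+i\zeta)}\Bigr| .
\]

Express $f(\la+i\zeta)-f(\la-i\zeta)$ by the Cauchy formula, in terms of the jump of $f$. This shows that $\mathcal T\varphi_0=\varphi_0$ for the positive function $\varphi_0(\la)=|f(\la+i\zeta)|\sin\pi Z(\la)$. By the Perron--Frobenius theorem, the eigenvalue $1$ is simple and has a positive left eigenvector.

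Suppose that $\varphi-\mathcal T\varphi=-(\mathcal T\varphi)(-q)$. Pairing with the left eigenvector shows that this constant is zero. So $\varphi$ is a multiple of $\varphi_0$ that vanishes at $-q$, and hence $\varphi=0$. The determinant is therefore non-zero, and $B>0$.

\begin{thebibliography}{99}\small

\bibitem{FF} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras, \emph{The thermodynamic limit of particle-hole form factors in the massless XXZ Heisenberg chain}, J. Stat. Mech. (2011) P05028.

\bibitem{LP} A. Luther and I. Peschel, Phys. Rev. B \textbf{12} (1975) 3908.

\bibitem{Hal} F. D. M. Haldane, Phys. Rev. Lett. \textbf{45} (1980) 1358.

\bibitem{BIK} N. M. Bogoliubov, A. G. Izergin and V. E. Korepin, Nucl. Phys. B \textbf{275} (1986) 687.

\bibitem{PKKG} M. Pustilnik, M. Khodas, A. Kamenev and L. I. Glazman, Phys. Rev. Lett. \textbf{96} (2006) 196405.

\bibitem{PWA} R. G. Pereira, S. R. White and I. Affleck, \emph{Exact edge singularities and dynamical correlations in spin-1/2 chains}, Phys. Rev. Lett. \textbf{100} (2008) 027206.

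\bibitem{IG} A. Imambekov and L. I. Glazman, Science \textbf{323} (2009) 228.

\bibitem{Sum} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras, \emph{A form factor approach to the asymptotic behavior of correlation functions in critical models}, J. Stat. Mech. (2011) P12010.

\bibitem{Dyn} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras, \emph{Form factor approach to dynamical correlation functions in critical models}, J. Stat. Mech. (2012) P09001.

\bibitem{SGCI} A. Shashi, L. I. Glazman, J.-S. Caux and A. Imambekov, Phys. Rev. B \textbf{84} (2011) 045408.

\bibitem{Koz2} K. K. Kozlowski, \emph{On singularities of dynamic response functions in the massless regime of the XXZ spin-1/2 chain}, arXiv:1811.06076; \emph{Long-distance and large-time asymptotic behaviour of dynamic correlation functions in the massless regime of the XXZ spin-1/2 chain}, arXiv:1903.00207.

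\bibitem{BM} G. Benfatto and V. Mastropietro, Rev. Math. Phys. \textbf{13} (2001) 1323.

\bibitem{Koz1} K. K. Kozlowski, \emph{On condensation properties of Bethe roots associated with the XXZ chain}, Commun. Math. Phys. \textbf{357} (2018) 1009.

\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.

\bibitem{OAI} OpenAI, \emph{The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$}, preprint (2026), github.com/openai/math.

\bibitem{Ryan} K. Ryan, \emph{The spin-1/2 Heisenberg XXZ chain and the Lorentz mirror model with loop weight 2}, arXiv:2608.21306.

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem{DGK} M. Dugave, F. G\"ohmann and K. K. Kozlowski, \emph{Functions characterizing the ground state of the XXZ spin-1/2 chain in the thermodynamic limit}, SIGMA \textbf{10} (2014) 043.

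\bibitem{YY} C. N. Yang and C. P. Yang, Phys. Rev. \textbf{150} (1966) 321 and 327.

\bibitem{TV} V. Tarasov and A. Varchenko, \emph{Completeness of Bethe vectors and difference equations with regular singular points}, Int. Math. Res. Not. (1995) 637.

\bibitem{Vla} A. A. Vladimirov, Theor. Math. Phys. \textbf{66} (1986) 102.

\bibitem{BO} A. Borodin and G. Olshanski, Commun. Math. Phys. \textbf{211} (2000) 335.

\bibitem{KMT} N. Kitanine, J. M. Maillet and V. Terras, \emph{Correlation functions of the XXZ Heisenberg spin-1/2 chain in a magnetic field}, Nucl. Phys. B \textbf{567} (2000) 554.

\bibitem{LR} E. H. Lieb and D. W. Robinson, Commun. Math. Phys. \textbf{28} (1972) 251.

\bibitem{HK} M. B. Hastings and T. Koma, Commun. Math. Phys. \textbf{265} (2006) 781.

\bibitem{SF} M. Suzuki and M. E. Fisher, J. Math. Phys. \textbf{12} (1971) 235.

\bibitem{COSW} Y.-B. Choe, J. G. Oxley, A. D. Sokal and D. G. Wagner, \emph{Homogeneous multivariate polynomials with the half-plane property}, Adv. Appl. Math. \textbf{32} (2004) 88.

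\end{thebibliography}
\end{document}
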